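\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Ta}{\mathcal{T}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{The distribution of lattice points in elliptic annuli\\ of all mesoscopic widths}
\author{Claude}
\date{Autonomous unpublished manuscript}
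\maketitle

\begin{abstract}
A conjecture of Bleher and Lebowitz predicts a Gaussian law for the
number of lattice points in an annulus of random radius, as soon as
the width tends to zero and the area to infinity. Hughes and Rudnick,
and Wigman, proved it for circles and for generic centred ellipses,
when the width decays more slowly than every power of the radius. We
prove it with no restriction on the width, for all ellipses containing
the origin apart from a set whose measure tends to zero. Moments are
computed only up to order four. The higher ones are replaced by a
rigidity theorem for stationary fields whose spectrum lies on the cone
over the rational normal quartic.
\end{abstract}

\section{Introduction}

Fix a smooth strictly convex domain $B\subset\R^2$ of area $A$, with
the origin in its interior, and put $N_B(t)=\#(\Z^2\cap tB)$. For
random $t$ the remainder $(N_B(t)-At^2)/\sqrt t$ has a limit law. This
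is due to Heath-Brown \cite{HB} for the circle, where the law is not
Gaussian, and to Bleher \cite{Bl} for ovals. Our subject is the
corresponding remainder for the annulus $(t+\rho)B\setminus tB$,
\[
S_B(t,\rho)=\frac{N_B(t+\rho)-N_B(t)-A(2t\rho+\rho^2)}{\sqrt t},
\]
where $t\in[T,2T]$ is random and $\rho=\rho(T)$. There are three regimes.

\noindent (1) In the {\em microscopic regime} $\rho T$ is constant.
Berry and Tabor \cite{BT} predict Poisson statistics. For Diophantine
centred ellipses, Eskin, Margulis and Mozes \cite{EMM} confirmed this
at the level of pair correlation.

\noindent (2) In the {\em macroscopic regime} $\rho$ does not tend to
zero. The limit laws, studied by Bleher and Lebowitz \cite{BL1}, are
in general not Gaussian.

\noindent (3) In the {\em mesoscopic regime} $\rho\to0$ and
$\rho T\to\infty$. Here Bleher and Lebowitz \cite{BL1} conjectured a
Gaussian law, and in \cite{BL2} they computed the variance for
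Diophantine ellipses.

The conjecture was proved by Hughes and Rudnick \cite{HR} for the
circle. Wigman proved it for $B=\{x^2+\alpha^2y^2\le1\}$ with $\alpha$
transcendental and strongly Diophantine \cite{W1}, and then for generic
centred ellipses \cite{W2}. All three theorems require
\begin{equation}\label{eq:slow}
\rho\gg T^{-\delta}\quad\text{for every }\delta>0 .
\end{equation}
For thinner annuli there are variance asymptotics under random
translations \cite{CLM,CGG}, and Poisson laws for rough random curves,
which depend on infinitely many parameters \cite{Si,Maj}. See
\cite{Sch} for a recent account. We know of no earlier Gaussian law for
elliptic annuli of width $T^{-\delta}$, for any fixed $\delta>0$.

In this paper we remove \eqref{eq:slow}. Let $\mathcal E$ be the
five-dimensional manifold of ellipses which have the origin in their
interior, and let $\mathbf m$ be any absolutely continuous probability
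measure on $\mathcal E$. Put $\sigma^2=2A\rho$. For an interval
$\mathcal J$ of radii let
\[
\Delta_B(\mathcal J)=\sup_{\A}\bigg|\frac1{|\mathcal J|}\meas\Big\{t\in\mathcal J:\
\frac{S_B(t,\rho)}{\sigma}\in\A\Big\}-\frac1{\sqrt{2\pi}}\int_\A e^{-x^2/2}dx\bigg|,
\]
where $\A$ runs over all intervals.

\begin{theorem}\label{thm:main}
Assume only that $\rho\to0$ and $\rho T\to\infty$. Then for every $\epsilon>0$,
\[
\lim_{T\to\infty}\mathbf m\big\{B\in\mathcal E:\ \Delta_B([T,2T])>\epsilon\big\}=0 .
\]
Moreover, if $H\le T$ and $H/\rho\to\infty$, then
$\Delta_B([t,t+H])\to0$ in probability, for $B$ of law $\mathbf m$ and
$t$ independent and uniform in $[T,2T]$.
\end{theorem}

\paragraph{Remarks:} 1. The range of widths is the whole range of the
conjecture. The variance is a quarter of that in \cite{W1}, because the
ellipses there have a fourfold symmetry.

2. The theorem falls short of the conjecture for an individual ellipse.
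The convergence is in measure, and gives almost everywhere convergence
only along subsequences. In particular it does not contain the theorems
of \cite{HR,W1,W2}, whose centred ellipses form a null set in
$\mathcal E$. For those ellipses we do not improve on \eqref{eq:slow}.

\medskip
The earlier proofs compute all moments of a smoothed count. If
$\rho=T^{-\delta}$, that computation breaks down at an order depending
on $\delta$, so another argument is needed. We smooth the count in
section \ref{sec:smooth}, and compute its second and fourth moments in
section \ref{sec:dist}. Moving the ellipse by amounts comparable to
$\rho$ makes any limit of the smoothed count a stationary field on
$\R^5$, with spectrum on the cone over the rational normal quartic.
Theorem \ref{thm:waves} says that such a field is Gaussian if it is
ergodic and satisfies a fourth moment bound. Section \ref{sec:unsmooth}
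returns to the sharp count.

Theorem \ref{thm:waves} is proved in section \ref{sec:waves}. A field
which is as far from Gaussian as possible turns out to have a Lie group
of symmetries, and two nearby orbits can separate only along this group.
This bounds from above the number of patterns which the field shows in a
large box. The symmetries themselves produce more patterns than the
bound allows.

The model for a theorem of this kind is that of Foia\c s and
Str\u atil\u a \cite{FS} on Kronecker spectra, though our proof is
different. The study of how nearby orbits drift apart is modelled on
Ratner \cite{R}, and the counting of patterns on slow entropy \cite{KT}.
We also borrow the idea of sated extensions from Austin \cite{Au}, and
that of velocity averaging from \cite{GLPS}. The degree four is used in
an essential way. For a quadratic curve, the limit laws of theta sums
\cite{Mar} show that no such rigidity should be expected. This is why we
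need all five parameters of the ellipse.

\section{Smoothing}\label{sec:smooth}

As in \cite{W1}, we trade the ellipse for a circle and a general lattice.
Let $\Lambda$ be a Haar-random lattice of covolume one, with dual
$\Lambda^*$, and let $c$ be uniform in $\R^2/\Lambda$. Let $t$ be
independent of these, with density $w(t/T)/T$. Here $w$ is smooth,
compactly supported in $(0,\infty)$, and positive on $[1,3]$. Write
$L=1/\rho$ and $e(x)=e^{2\pi ix}$. For $f\in L^2(\R^2)$ define
\[
W_T(f)=\rho\sum_{k\in\Lambda^*\setminus\{0\}}f(\rho k)\,e(k\cdot c+t|k|).
\]
Siegel's formula \cite{Sie} states that
$\E\sum_{k\in\Lambda^*\setminus\{0\}}F(k)=\int F$. Together with
Parseval's identity in $c$ it gives, for each fixed $t$,
\begin{equation}\label{eq:iso}
\E|W_T(f)|^2=\|f\|_2^2 .
\end{equation}
The smooth version of theorem \ref{thm:main} is the following.

\begin{theorem}\label{thm:smooth}
If $\rho\to0$ and $\rho T\to\infty$, then for every $f\in L^2(\R^2)$ the
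variable $2\Re W_T(f)$ converges in law to a centred Gaussian of
variance $2\|f\|_2^2$.
\end{theorem}

\section{The distribution of $W_T$}\label{sec:dist}

\subsection{The fourth moment}

Fix a small absolute constant $\epsilon_0$. Call a smooth function $f$
{\em narrow} if it is supported in a disc
$|\eta-\eta_0|<\epsilon_0|\eta_0|$.

\begin{proposition}\label{prop:fourth}
If $f$ is narrow and $\mathcal K$ is a compact set of lattices, then
\[
\limsup_{T\to\infty}\E\big[1_{\Lambda\in\mathcal K}|W_T(f)|^4\big]\le2\|f\|_2^4 .
\]
\end{proposition}

\begin{proof}
Averaging over $c$ gives
\[
\E_c|W_T(f)|^4=\rho^4\sum_{k,h,h'\in\Lambda^*}
f(\rho k)f(\rho(k+h+h'))\overline{f(\rho(k+h))f(\rho(k+h'))}\,e(t\Phi),
\]
where $\Phi=|k|+|k+h+h'|-|k+h|-|k+h'|$. In every nonzero term,
$|k|\asymp L$ and $|h|,|h'|\ll\epsilon_0|k|$. We split the terms into three kinds.

{\em Collinear terms.} For a primitive $n\in\Lambda^*$, taken up to sign,
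let $W_n$ be the part of $W_T(f)$ coming from the multiples of $n$. The
collinear terms sum to $\sum_n\E_c|W_n|^4$, and
$\E_c|W_n|^4\ll\rho|n|^{-3}$. Let $n_0$ be a shortest vector. Every other
$n$ has $|n|\ge1$, so these $n$ contribute $O(\rho)$ on average, by
Siegel's formula. As $W_{n_0}$ is a conditional expectation of $W_T(f)$,
\[
\E_c|W_T(f)|^4-\E_c|W_{n_0}|^4\ge0 .
\]
On $\mathcal K$ the subtracted term is $O(\rho)$. It therefore suffices
to show that the non-collinear terms have mean at most
$2\|f\|_2^4+o(1)$ over {\em all} lattices.

{\em Diagonal terms.} These are the non-collinear terms with $h=0$ or
$h'=0$. They are present only if $\Lambda^*$ has two independent vectors
of length $O(L)$, and then $\Lambda^*$ has $O(L^2)$ points of such
length. So their sum is uniformly bounded. For each $\Lambda$ it tends
to $2\|f\|_2^4$, and hence so does its mean.

{\em The remaining terms.} Consider the integers $a_1=k\wedge h$,
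$a_2=k\wedge h'$, $a_3=h\wedge h'$. By symmetry we may assume
$|a_2|\le|a_1|$. From
\begin{equation}\label{eq:plucker}
a_1h'=a_2h-a_3k
\end{equation}
we get $a_3\ll\epsilon_0|a_1|$, $a_1\ne0$, and $E:=|a_2|+|a_3|>0$.
The integral $2\times3$ matrices with minors $a_1,a_2,a_3$ of greatest
common divisor $d$ form $\sigma_1(d)=\sum_{j\mid d}j$ free orbits of
$SL_2(\Z)$. We unfold each orbit to an integral over $SL_2(\R)$. In the
coordinates $k\in\R^2$ and $\xi\in\R$, with
$h=\xi k+a_1k^\perp/|k|^2$ and $h'$ given by \eqref{eq:plucker}, Haar
measure is a constant times $dk\,d\xi/|a_1|$.

The Hessian of the norm gives
\[
\Phi=\int_0^1\!\!\int_0^1\frac{(a_1-s'a_3)(a_2+sa_3)}{|k+sh+s'h'|^3}\,ds\,ds' .
\]
On the support of the integrand we have
$\partial_\xi^j\Phi\ll_j|a_1|E/L^3$, and
\begin{align*}
|k|^3\Phi/a_1&=a_2+a_3/2+O(\epsilon_0E),\\
|k|^3\partial_\xi\Phi/a_1&=-3\iint(s+s'a_2/a_1)(a_2+sa_3)\,ds\,ds'+O(\epsilon_0E).
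\end{align*}
If $|a_2+a_3/2|\ge E/100$, then $|\Phi|\gg|a_1|E/L^3$. Otherwise
$|a_2|\le|a_3|$, so $a_2/a_1\ll\epsilon_0$, and the second line is within
$E/20$ of $-a_3/4$. Then $|\partial_\xi\Phi|\gg|a_1|E/L^3$. We integrate
by parts in $t$ in the first case and in $\xi$ in the second. With
$X=L^3/T$, an orbit contributes
\[
\ll\rho^4L^2|a_1|^{-1}(1+|a_1|E/X)^{-5}.
\]
For every $X>0$ we have
$\sum_{a\ge1}\sum_{1\le E\le2a}(E/a)(1+aE/X)^{-5}\ll X$. Removing the
common factor $d$, the total is therefore
\[
\ll\rho^2X\sum_d\frac{\sigma_1(d)}{d^3}\ll\frac1{\rho T}\to0 .\qedhere
\]
\end{proof}

\subsection{Stationary waves}

We identify the dual of $\R^{M+1}$ with the polynomials $p(z)$ of degree
at most $M$, in such a way that $\langle p,v_z\rangle=p(z)$ for
$v_z=(1,z,\dots,z^M)$. The polynomial $p$ stands for the character
$e^{i\langle p,\cdot\rangle}$.

Let $G=\R^5$. A {\em system} is a measure preserving action of $G$ on a
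standard probability space $(\Omega,\PP)$. We write $\I$ for its
invariant $\sigma$-algebra. Actions are written on the right. We freely
use Mackey's theorem that an action of a second countable locally
compact group on a measure algebra has a point model, which can be taken
compact and continuous. Fix $\beta\ge1$ and let
\[
\Sigma=\{\lambda(z-\theta)^4:\ \beta^{-1}\le|\lambda|\le\beta,\ |\theta|\le\beta\}.
\]
If $W\in L^2(\Omega)$ has spectrum in $\Sigma$, then $W_I$ denotes its
spectral projection to $\{\theta\in I\}$.

\paragraph{Definition:} A function $W\in L^2(\Omega)$ with spectrum in
$\Sigma$ is a {\em wave} if $\|W_I\|_4\ll|I|^{1/2}$ for all intervals
$I$. We write $\HH$ for the $L^2$-closure of the space of waves.

\medskip
The space $\HH$ is preserved by complex conjugation, by conditional
expectations on factors, and by automorphisms commuting with $G$. The
spectral measure of each $W\in\HH$ has absolutely continuous
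$\theta$-marginal.

\begin{lemma}\label{lem:wick}
Every real wave satisfies $\E[W^4\mid\I]=3\,\E[W^2\mid\I]^2$.
\end{lemma}

\begin{proof}
Take closed intervals of length $\epsilon$, separated by gaps of length
$\epsilon^3$, and running through $[-\beta,\beta]$. Then
$\|W-\sum W_I\|_4\ll\epsilon^{1/2}$ and $\sum\|W_I\|_4^4\ll\epsilon$. The
spectrum of a product lies in the sum of the spectra, and any four of
the polynomials $(z-\theta)^4$ are linearly independent. So
$\E[W_{I_1}W_{I_2}W_{I_3}W_{I_4}\mid\I]=0$ if some interval occurs only
once. For the same reason, if $I\ne J$, the spectra of $W_I^2$ and
$W_J^2$ meet at most in $0$. Hence
$\E[W_I^2W_J^2\mid\I]=\E[W_I^2\mid\I]\,\E[W_J^2\mid\I]$. Sum these
identities and let $\epsilon\to0$.
\end{proof}

By polarization, the conditional mixed fourth moments of waves are given
by Wick's formula. In an ergodic system it follows that
$\HH\subset L^4$, and that Wick's formula for fourth moments holds on
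all of $\HH$.

\begin{theorem}\label{thm:waves}
In an ergodic system, every real $W\in\HH$ is Gaussian.
\end{theorem}

\begin{proof}[Proof of theorem \ref{thm:smooth}, given theorem \ref{thm:waves}]
By \eqref{eq:iso}, each sequence $T\to\infty$ has a subsequence along
which the $W_T(f)$ converge jointly in law to variables $W(f)$, linear in
$f$. Let $f$ be narrow. Proposition \ref{prop:fourth} and Fatou's lemma give
\begin{equation}\label{eq:sub}
\E|W(f)|^4\le2\|f\|_2^4 .
\end{equation}
Since $\E_c|W_T(f)|^2\to\|f\|_2^2$ for each $\Lambda$, the proposition
also gives $\E|W(f)|^2=\|f\|_2^2$. So $|W_T(f)|^2$ is uniformly
integrable. Narrow functions span a dense subspace, and hence $W$ is an
isometry.

Next, the law of $W$ is invariant under $f\mapsto e(\phi)f$ for every
$\phi$ in the span of
\begin{equation}\label{eq:five}
\eta_1,\quad\eta_2,\quad|\eta|,\quad(\eta_1^2-\eta_2^2)/|\eta|,\quad\eta_1\eta_2/|\eta| .
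\end{equation}
For the first three, translate $c$ or $t$ by $O(\rho)$. For the last two,
let $S$ be symmetric and traceless, and put $g=\exp(\rho S/t)$. The map
$(\Lambda,c)\mapsto(g^{-1}\Lambda,g^{-1}c)$ preserves measure. It
replaces $f(\eta)$ by $f(g\eta)\,e(t(|g\eta|-|\eta|)/\rho)$, which tends
to $f(\eta)\,e(\eta\cdot S\eta/|\eta|)$ in $L^2$. Now use \eqref{eq:iso}.

Put $\theta=\tan(\frac12\arg\eta)$ and $\lambda=|\eta|(1+\theta^2)^{-2}$.
The span of \eqref{eq:five} consists of the functions $\lambda P(\theta)$
with $\deg P\le4$. We thus obtain a system in which the spectral measure
of $W(f)$ is the image of $|f|^2d\eta$ under the injective map
$\eta\mapsto\lambda(z-\theta)^4$.

Let $f$ be narrow and supported away from the negative axis. By
\eqref{eq:sub}, $W(f)$ is a wave for large $\beta$. Lemma \ref{lem:wick} gives
\[
2\,\E\big[\E[|W(f)|^2\mid\I]^2\big]=\E|W(f)|^4\le2\big(\E|W(f)|^2\big)^2 ,
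\]
so $\E[|W(f)|^2\mid\I]$ is constant. Functions with disjoint supports
give conditionally orthogonal variables. By polarization and a partition
of unity, $\E[|W(f)|^2\mid\I]=\|f\|_2^2$ for all $f$.

Now take any $f\in C_c^\infty$ supported away from the closed negative
axis. Apply lemma \ref{lem:wick} to the cut-offs of $2\Re W(f)$ to
rational intervals. It shows that in almost every ergodic component
$2\Re W(f)$ is a wave of variance $2\|f\|_2^2$. By theorem
\ref{thm:waves} it is Gaussian. Such $f$ are dense, and the subsequence
was arbitrary.
\end{proof}

\section{Waves are Gaussian}\label{sec:waves}

Throughout this section we suppose that theorem \ref{thm:waves} is
false. Propositions \ref{prop:upper} and \ref{prop:lower} below then
contradict each other.

\subsection{An extremal wave and its symmetries}

Let $\HH^+$ be the part of $\HH$ on which $\lambda>0$. A
{\em self-joining} is a measure on $\Omega^2$ which has both marginals
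$\PP$ and is invariant under the diagonal action of $G$.

\begin{proposition}\label{prop:lie}
There is an ergodic system with $\HH^+\ne0$ and the following structure.
\begin{enumerate}
\item[(i)] A Lie group $\Sy$ acts on $\Omega$, preserving $\PP$. The
group $G$ acts through the centre of $\Sy$, and the representation $\pi$
of $\Sy$ on $\HH^+$ is faithful.
\item[(ii)] There is a finite tuple $\W$ of smooth vectors of $\HH^+$ with
$d\pi(a)\W\ne0$ for all $a\ne0$ in the Lie algebra $\s$ of $\Sy$.
\item[(iii)] There is $\delta_1>0$ as follows. If an ergodic self-joining
has $d:=\|\W(\omega')-\W(\omega)\|_2<\delta_1$, then there is $a\in\s$ with
$|a|\ll d$ and $W(\omega')=(\pi(\exp a)W)(\omega)$ for all $W\in\HH^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: an extremal problem.} After approximating and scaling a
counterexample, we find a real wave $W$ and $|\zeta|=1$ for which
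\[
\mathcal F(W):=\Re\,\zeta\big(\E e^{iW}-e^{-\|W\|_2^2/2}\big)>0 .
\]
Fix $C_0$ with $\|W_I\|_2^2\le C_0|I|$ for all $I$. Call a real element
of $\HH$, in any ergodic system, {\em admissible} if it obeys this bound.
In each system the admissible elements form a convex set. Let $F_0>0$ be
the supremum of $\mathcal F$ over admissible elements of all ergodic systems.

The supremum is attained. The fields $x\mapsto W(\omega x)$ of a
maximizing sequence are band limited with bounded variance, so their laws
on $C(G)$ are tight. A limit is stationary with spectrum in $\Sigma$. For
smooth real $\chi$, the multiplier $\chi(\theta)$ is convolution with a
Schwartz function. Second moments converge and fourth moments are lower
semicontinuous, so the limit $W$ has $\mathcal F(W)=F_0$ and
\[
\|\chi(\theta)W\|_2^2\le C_0\textstyle\int\chi^2,\qquad
\|\chi(\theta)W\|_4^4\le3\|\chi(\theta)W\|_2^4 .
\]
Thus $W$ is a wave, and by lemma \ref{lem:wick} each
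$\E[(\chi(\theta)W)^2\mid\I]$ is constant. So almost every ergodic
component is admissible and has the same variance. Some component is
therefore a {\em maximizer}.

{\em Step 2: maximizers are locally finite dimensional.} Let $Z$ and
$Z_0\pm Y$ be maximizers in one ergodic system, the last two within
$\delta_0$ of $Z$. Then $Z_0$ is admissible, and
$\|Y\|_4\ll\|Y\|_2\le\delta_0$. Taylor's formula gives
\begin{align*}
0&\le\mathcal F(Z_0+Y)+\mathcal F(Z_0-Y)-2\mathcal F(Z_0)\\
&=-F_0\|Y\|_2^2+\langle \mathsf KY,Y\rangle+O(\delta_0\|Y\|_2^2),
\end{align*}
where the symmetric operator $\mathsf K$ on the real part of $\HH$ is defined by
\[
\langle \mathsf KY,Y\rangle=-\Re\,\zeta\Big(\E\big[(e^{iZ}-\E e^{iZ})Y^2\big]
+e^{-\|Z\|_2^2/2}\langle Z,Y\rangle^2\Big).
\]
If $Y_i$ is a real orthonormal basis, Wick's formula shows that the
functions $Y_iY_j-\delta_{ij}$, $i\le j$, are orthogonal, of norm $1$ or
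$\sqrt2$. By Bessel's inequality the Hilbert--Schmidt norm of $\mathsf K$
is $O(1)$. Let $P$ project to the eigenvalues exceeding $F_0/4$. It has
bounded rank, and for a small fixed $\delta_0$ we get
$\|Y\|_2\ll\|PY\|_2$. Hence for each $j$, the size of a $2^{-j}$-separated
set of maximizers within $\delta_0$ of a maximizer is bounded, uniformly
over all ergodic systems.

{\em Step 3: saturation.} Build a tower of ergodic extensions as follows.
For every stage, every $Z$ in a countable dense set of maximizers of that
stage, and every $j$, we pass at some later stage to an ergodic extension
in which the packing number of step 2 is as large as possible. Let $\M$
be the closure, in the inverse limit, of the maximizers of all stages.
Suppose that a maximizer in an ergodic extension of the limit lies at
distance less than $\delta_0$ from $\M$. By maximality of the packings it
is within $2^{-j}$ of $\M$ for all $j$, so it belongs to $\M$.

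Fix $Z\in\M$. Let $\M_0$ consist of the points joined to $Z$ by chains
in $\M$ with steps less than $\delta_0/2$. It is closed and
$G$-invariant. Let $\Omega$ be the factor that it generates. An ergodic
extension of $\Omega$ can be joined ergodically with the inverse limit
over $\Omega$. So in any such extension, a maximizer at distance less
than $\delta_0/2$ from $\M_0$ belongs to $\M_0$.

Consider an ergodic self-joining of $\Omega$ with
$\|Z(\omega')-Z(\omega)\|_2<\delta_0/2$. Following chains, we see that the
two copies of $\M_0$ coincide. So the joining is the graph of an element
of $\Sy'$, the group of automorphisms of $\Omega$ which commute with $G$
and preserve $\M_0$. Give $\Sy'$ the topology of pointwise convergence on
$\M_0$. By step 2, the points reached by chains of a given length form a
totally bounded set. Hence $\{s:\|sZ-Z\|_2<\delta_0/2\}$ is relatively
compact, and $\Sy'$ is locally compact.

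{\em Step 4: a Lie quotient.} By the Gleason--Yamabe theorem \cite{MZ}, a
locally compact group $\Sy'$ has an open subgroup $\Sy''$ in which every
neighbourhood of the identity contains a compact normal subgroup $N$ with
$\Sy''/N$ a Lie group. The image of $G$ is connected, so it lies in $\Sy''$.

Choose finitely many elements of $\M_0$, including $Z$, and
$\epsilon<\delta_0/6$, so that any $s$ moving them by less than
$3\epsilon$ lies in a compact set $\mathcal O\subset\Sy''$. For small $N$
they are within $\epsilon$ of nonzero real $N$-invariant smooth vectors of
$\HH$. Replace $\Omega$ by the factor generated by the $N$-invariant part
of $\HH$. Let $\Sy$ be the quotient of $\Sy''$ which acts faithfully on
this factor, and let $\W$ consist of the $\HH^+$-components of the smooth
vectors just chosen. Then (i) holds.

An ergodic self-joining of the factor lifts to an ergodic self-joining
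of the old system. So if $d$ is small, it is the graph of an element of
the image of $\mathcal O$. By faithfulness and compactness we can add
finitely many smooth vectors to $\W$ so that (ii) holds, and so that no
element of that image other than $1$ fixes $\W$. Then (iii) follows.
\end{proof}

From now on we work in this system, and write $a$ for the operator
$d\pi(a)$ on smooth vectors. We regard $\theta$ as a bounded self-adjoint
operator on $\HH^+$. It commutes with $\Sy$ and has no eigenvalues.

\subsection{Polynomials in the Lie algebra}

\paragraph{Definition:} A polynomial $u(z)$ with coefficients in $\s$ has
{\em order} at least $j$ if it is divisible by $(z-\theta)^j$ as a
polynomial with operator coefficients. Equivalently,
$u(\theta)=\dots=u^{(j-1)}(\theta)=0$. A {\em block of type} $(M,m)$, where
$2m\ge M+4$, is a nonzero polynomial of degree at most $M$ and order at least $m$.

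\medskip
The image of $v_z\in G$ acts as $i\lambda(z-\theta)^4$, and is a block of
type $(4,4)$. Every block has $4\le m\le M$. Also $m<\dim\s$. To see this,
write $u=\sum_{i\le d}p_i(z)a_i$ with $d\le\dim\s$ and the $p_i$ linearly
independent. If $m\ge d$, then the Wronskian of the $p_i$, evaluated at
$\theta$, annihilates each $a_i$. This Wronskian is an injective
operator, so $u=0$.

Fix a block $u$, of type $(M,m)$, with $m$ as large as possible.

\begin{lemma}\label{lem:bi}
Let $(M',m')$ be $(M,m)$ or $(4,4)$. Suppose that a polynomial $b(z,w)$
with coefficients in $\s$ has degree at most $M$ and order at least $m-1$
in $z$, and degree at most $M'$ and order at least $m'-1$ in $w$. Then $b=0$.
\end{lemma}

\begin{proof}
Otherwise write $b=(z-w)^l\tilde b$ with $\tilde b(z,z)\not\equiv0$. Expand
in powers of $z-\theta$ and $w-\theta$. Multiplying by
$z-w=(z-\theta)-(w-\theta)$ does not change the lowest power of either
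variable. So $\tilde b$ is divisible by $(z-\theta)^{m-1}(w-\theta)^{m'-1}$.
Hence $\tilde b(z,z)$ is a block of type $(M+M',m+m'-2)$, contrary to the
choice of $m$.
\end{proof}

Apply the lemma to $[c(z),c'(w)]$. It shows that the values of all
polynomials $c$ of degree at most $M$ and order at least $m-1$ span an
abelian subalgebra $V$. We let $V$ act on $\Omega$ through the
exponential map. We let $U=\R^{M+1}$ act through the linear map
$v_z\mapsto u(z)\in V$.

Let $X$ be the joint spectrum of $G\times V$ on $\HH^+$. Each $a\in V$
acts as $i$ times a real function on $X$, which we again call $a$. To a
point of $X$ belong its $G$-frequency $q=\lambda(z-\theta)^4$ and its
$U$-frequency $p$. The latter has degree at most $M$ and is divisible by
$(z-\theta)^m$.

Let $\D$ be the space of polynomials $c$ of degree at most $M$ and order
at least $m-1$ whose values vanish on $\{p=0\}\subset X$. Put
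$n=\dim\D$. Since $u\in\D$, we have $n\ge1$.

\subsection{An upper bound for the number of patterns}

Let $\Gamma=G\times U$, $\Pi_K=[-1,1]^5\times[-K,K]^{M+1}$, and
$D_{r,R}(y,x)=(ry,Rx)$. The {\em pattern} of $\omega$ is the function
$\W_\omega(g)=\W(\omega D_{r,R}g)$ on $\Pi_1$. We measure patterns in the
normalized $L^2$ norm, and write $d_{r,R}(\omega,\omega')$ for the
distance between two of them.

\paragraph{Definition:} A finite partition $\mathcal P$ of $\Omega$
{\em $\delta$-describes} the patterns at scale $(r,R)$ if there is a
$\mathcal P$-measurable map $\omega\mapsto\hat\W_\omega$ with
$\E\|\W_\omega-\hat\W_\omega\|^2\le2\delta^2$.

\begin{proposition}\label{prop:upper}
For every sufficiently small $\delta>0$ there are $r$ and arbitrarily
large $R$ such that some partition with at most $R^{n+1/4}$ cells
$\delta$-describes the patterns at scale $(r,R)$.
\end{proposition}

\paragraph{Tangent spaces.} Let $\Ta_\theta=\Ta_\theta^G\times\Ta_\theta^U$
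be the space of frequencies of $\Gamma$ whose two components are divisible
by $(z-\theta)^3$ and $(z-\theta)^{m-1}$ respectively. Let
$\No_\theta\subset\Gamma$ be its annihilator. Since $2(m-1)>M$,
\begin{equation}\label{eq:transv}
\Ta_\theta\cap\Ta_{\theta'}=0,\qquad\No_\theta+\No_{\theta'}=\Gamma\qquad(\theta\ne\theta').
\end{equation}
Stratify the spectrum of $\Gamma$ by the exact multiplicity $j$ of
$\theta$ as a root of $p$, with $p=0$ as a separate stratum. Call a set
{\em tame} if it is a finite union of compact subsets of strata. Vectors
with tame spectrum are dense in $\HH^+$.

If $p\ne0$, then $\theta$ is its only root of multiplicity above $M/2$,
and is a simple root of $p^{(j-1)}$. So on the part of a tame set where
$p\ne0$, $\theta$ is a Lipschitz function of $p$. Expanding
$(z-\theta')^m$ to first order in $\theta'-\theta$, we find that any two
points of a tame set satisfy
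\[
\dist(p-p',\Ta^U_\theta)\ll|\theta-\theta'|\,|p-p'| .
\]
This is also clear when $p$ or $p'$ is zero, and the same holds for $q$.
Thus the differences of points with $\theta\in I$ lie in a closed cone
$\mathcal C_I$, in which each of the two components is within angle
$O(|I|)$ of the corresponding factor of $\Ta_\theta$, for $\theta\in I$.
This cone is invariant under every $D_{r,R}$.

\paragraph{Limits of orbits.} Take a compact model for the action. Fix a
countable dense family of tame vectors, stable under rational cut-offs
$W\mapsto W_I$ and under projection to the $U$-invariant vectors.
Consider the following countably many functions $F$: a dense set of
continuous functions $\phi$, and the functions $|W-\phi|^4$, where $W$ is
in the family or is a component of $\W$. Consider also the following
weights $\psi$ on $\Gamma$: indicators of rational boxes, and
$(1+|y|)^{-6}(1+|x|)^{-M-2}$.

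Apply Wiener's pointwise ergodic theorem for $U$, then the mean ergodic
theorem for $G$, and then Egorov's theorem. We get $r_\ell,R_\ell\to\infty$
and sets $\Omega_\ell$ with $\PP(\Omega_\ell)\to1$, such that for each $F$ and $\psi$,
\[
\int\psi(g)F(\omega D_{r_\ell,R}\,g)\,dg\to\E F\int\psi\qquad(\ell\to\infty),
\]
uniformly for $\omega\in\Omega_\ell$ and $R\ge R_\ell$. Discarding a null
set, we may assume that for each $W$ in the family, $g\mapsto W(\omega g)$
is tempered with Fourier support in the spectrum of $W$.

Take $\omega^0_\ell,\dots,\omega^Q_\ell\in\Omega_\ell$ and
$R'_\ell\ge R_\ell$, and put $D_\ell=D_{r_\ell,R_\ell'}$. Along a
subsequence there are probability measures $\mu_g$ on $\Omega^{Q+1}$ such that
\[
F(\omega^0_\ell D_\ell g,\dots,\omega^Q_\ell D_\ell g)\rightharpoonup\int F\,d\mu_g
\]
weakly in $L^1_{loc}(dg)$, for all continuous $F$. By approximation in
$L^4$, this also holds for products of up to four translates of our
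vectors and their conjugates, and for averages of such products over
bounded sets of translates. For almost every $g$, the measure $\mu_g$ is
$\Gamma$-invariant and has all marginals $\PP$. We call the family
$(\mu_g)$ a {\em limit}.

For the next two lemmas we use only the first two coordinates. Define
contractions $P_g$ of $\HH^+$, commuting with $\Gamma$, by
\[
\langle P_gW,W'\rangle=\int W(\omega^1)\overline{W'(\omega^0)}\,d\mu_g .
\]

\begin{lemma}\label{lem:transport}
(i) For $W,W'\in\HH^+$, let $f(g,\theta)$ be the density of the measure
$I\mapsto\langle P_gW_I,W'\rangle$. For almost every $\theta$, the function
$f(\cdot,\theta)$ is invariant under $\No_\theta$. If $W'$ is
$U$-invariant, then $\langle P_gW,W'\rangle$ does not depend on the
$U$-component of $g$.

(ii) For almost every $g$, almost all $G$-ergodic components of $\mu_g$
define the same operator $P_g$.
\end{lemma}

\begin{proof}
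Let $W,W'$ belong to the countable family, and put
$F_I=W_I(\omega^1)\overline{W'_I(\omega^0)}$. Along the rescaled orbits,
$F_I$ gives functions of $g$ which are bounded in a polynomially weighted
$L^2$ space and have Fourier support in $\mathcal C_I$. So their weak
limit $\langle P_gW_I,W'\rangle$ has Fourier support in $\mathcal C_I$.

(i) Subdividing $I$, we see that this Fourier support lies in
$\bigcup_{\theta\in\bar I}\Ta_\theta$. The statement extends to all $W,W'$
by density. Test against countably many Schwartz functions and
differentiate in $I$. For almost every $\theta$, the bounded function
$f(\cdot,\theta)$ then has Fourier support in $\Ta_\theta$, so it is
$\No_\theta$-invariant. For the last claim we may take $W$ to be
$U$-invariant too, and then it holds before the limit.

(ii) Let $I,J$ be so short, relative to their distance, that
$\mathcal C_I\cap\mathcal C_J=\{0\}$. Let $\mathsf A$ denote averaging over
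a fixed cube in $G$. Let $h_\ell\rightharpoonup h$ and
$h'_\ell\rightharpoonup h'$ be the functions of $g$ obtained from
$\mathsf AF_I$ and $\mathsf AF_J$. If $\hat\phi$ is smooth and compactly
supported, the Fourier supports of $\phi h_\ell$ and $\phi h_\ell'$ meet
in a fixed compact set, on which the transforms converge uniformly. By
Plancherel's theorem, $h_\ell\overline{h'_\ell}\rightharpoonup h\overline{h'}$.
So $\mathsf AF_I$ and $\mathsf AF_J$ are uncorrelated under $\mu_g$.

Letting the cube grow, we find that the conditional expectations
$\xi_I=\E_{\mu_g}[F_I\mid\I]$ and $\xi_J$ are uncorrelated. Now $\xi_I$ is
additive in $I$, so this holds for all rational intervals with disjoint
closures. For a fine partition into intervals it follows that
\[
\operatorname{Var}\Big(\sum_I\xi_I\Big)\le3\sum_I\|W_I\|_4^2\|W'_I\|_4^2
\ll\sum_I\|W_I\|_2^2\|W'_I\|_2^2\to0 .
\]
So $\sum_I\xi_I=\E_{\mu_g}[W(\omega^1)\overline{W'(\omega^0)}\mid\I]$ is constant.
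\end{proof}

Put $E(g)=\int|\W(\omega^1)-\W(\omega^0)|^2d\mu_g$. By lemma
\ref{lem:transport}(ii) and proposition \ref{prop:lie}, for almost every $g$,
\begin{equation}\label{eq:graph}
E(g)<\delta_1^2\ \Longrightarrow\ P_g=\pi(\exp a(g)),\quad|a(g)|^2\ll E(g).
\end{equation}

\begin{lemma}\label{lem:linear}
Consider a sequence of limits in which the mean of $E$ over $\Pi_1$ is at
most $\delta^2$, with $\delta\to0$. Then \eqref{eq:graph} applies on balls
which exhaust $\Gamma$. Along a subsequence, $a/\delta$ converges boundedly
almost everywhere on compact sets to a polynomial
\[
c(y,x)=c_0(y)+c_1(x),
\]
where $c_1$ is linear and $z\mapsto c_1(v_z)$ belongs to $\D$. The degree
and coefficients of $c$ are bounded in terms of the system alone.
\end{lemma}

\begin{proof}
All statements below hold almost everywhere.

{\em Growth.} Write $E(g)=\int E(g,\theta)\,d\theta$, using the spectral
density of $\W(\omega^1)-\W(\omega^0)$. By lemma \ref{lem:transport}(i),
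$E(\cdot,\theta)$ is $\No_\theta$-invariant. There is a fixed $\kappa\in L^1$ with
\begin{equation}\label{eq:dom}
E(g,\theta)\le\kappa(\theta)E(g).
\end{equation}
If $E(g)<\delta_1^2$, this follows from \eqref{eq:graph} and
$\|(\pi(\exp a)\W-\W)_I\|\le\|(a\W)_I\|$. Otherwise it holds because
$E(g,\theta)$ is at most four times the density of $\W$. Choose $\tau>0$
with $\int_I\kappa\le\frac12$ whenever $|I|\le2\tau$. For any such $I$,
\[
E(g)\le2\int_{\theta\notin I}E(g,\theta)\,d\theta
\le2\int_{\theta\notin I}\kappa(\theta)\int E(g+v)\,d\chi_\theta(v)\,d\theta ,
\]
where $\chi_\theta$ is the uniform measure on any ball in $\No_\theta$.

Apply this twice, with balls of radius $1/4$ about $0$, the second time
leaving out the $\tau$-neighbourhood of the first angle. By
\eqref{eq:transv}, the sum of the two displacements has bounded density.
Hence $E\ll\delta^2$ on the ball $|g|\le1/2$.

By \eqref{eq:transv} and compactness there is also $\gamma<1$ as follows.
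For each $g\ne0$, the affine space $g+\No_\theta$ meets the open ball of
radius $\gamma|g|$, except for $\theta$ in an interval of length $\tau$.
Choosing $\chi_\theta$ accordingly, we get
$\sup_{|g|\le s}E\ll\sup_{|g|\le\gamma s}E$ for all $s$. Therefore
\[
E(g)\ll\delta^2(1+|g|)^{C}.
\]
So $c_\delta=a/\delta$ is defined on growing balls. It has a weak-$*$
limit point $c$, with $|c(g)|\ll(1+|g|)^{C}$.

{\em Linearization.} For a smooth vector $W$ we have
$\|(\pi(\exp a)W-W-aW)_I\|\le\|(a^2W)_I\|$. So on compact sets, the density
of $I\mapsto\langle c_\delta(g)W_I,W'\rangle$ is $\No_\theta$-invariant up
to an error of $O(\delta)$ times a fixed integrable function of $\theta$.
For $c$ the invariance is exact.

Let $\mathsf G(\theta)$ be the density of the Gram form
$I\mapsto\Re\langle a\W_I,a'\W_I\rangle$ on $\s$. Its integral $\mathsf G$
is invertible. Let $\chi_\theta$ be uniform on the unit ball of
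$\No_\theta$. Then
\[
c_\delta=\chi*c_\delta+O(\delta),\qquad
\chi=\mathsf G^{-1}\int\mathsf G(\theta)\chi_\theta\,d\theta .
\]
By \eqref{eq:transv}, the matrix-valued measure $\chi*\chi$ is absolutely
continuous. So $c_\delta=\chi*\chi*c_\delta+O(\delta)$ converges pointwise.

{\em The form of the limit.} The function $\mathsf G(\theta)c$ has Fourier
support in $\Ta_\theta$. A nonzero frequency lies in at most one
$\Ta_{\theta_0}$. Integrate over the complement of a neighbourhood of
$\theta_0$, so short that the resulting matrix is invertible. We see that
$\hat c$ vanishes near that frequency. So $c$ is a polynomial, and the
growth bound controls its degree and coefficients.

The space $\No_\theta$ is spanned by the derivatives of $v_z$ at
$z=\theta$, of orders less than $3$ in $G$ and less than $m-1$ in $U$. So
the invariance says that the directional derivative $\partial_{v_z}c(g)$,
as a polynomial in $z$, has order at least $3$ for $v_z\in G$, and at
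least $m-1$ for $v_z\in U$. By lemma \ref{lem:bi},
$\partial_{v_z}\partial_{v_w}c=0$ whenever $v_z\in U$. Thus $c=c_0+c_1$ with
$c_1$ linear. The last claim of lemma \ref{lem:transport}(i) shows that
the values of $c_1$ vanish on $\{p=0\}$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:upper}]
Give the polynomials of lemma \ref{lem:linear} the distance whose square
is the mean of $\|(c-c')(g)\W\|^2$ over $\Pi_K$. A $\frac13$-separated set
of them has at most $C_1K^n$ elements, with $C_1$ independent of $K\ge1$.
Fix $K$ with $C_1\le K^{1/8}$, and let $Q=\lfloor C_1K^n\rfloor+1$.

We claim that for each small $\delta$, all large $\ell$ and all
$R\ge R_\ell$, there are no points $\omega^0,\dots,\omega^Q\in\Omega_\ell$ with
\[
d_{r_\ell,R}(\omega^i,\omega^0)\le\delta,\qquad
d_{r_\ell,KR}(\omega^i,\omega^j)>\delta/2\qquad(1\le i,j\le Q,\ i\ne j).
\]
Otherwise we obtain a limit for each $\delta$ in a sequence tending to
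$0$. In it, $\W(\omega^i)=(\pi(\exp a^i(g))\W)(\omega^0)$ holds
$\mu_g$-almost surely, for $g\in\Pi_K$. Lemma \ref{lem:linear} then gives
$Q$ polynomials at mutual distances at least $\frac12$. This is impossible.

So a subset of $\Omega_\ell$ of $d_{r_\ell,R}$-diameter at most $\delta$ is
covered by $K^{n+1/8}$ sets of $d_{r_\ell,KR}$-diameter at most $\delta$.
Fix a large $\ell$. By separability, finitely many sets of
$d_{r_\ell,R_\ell}$-diameter at most $\delta$ cover all of $\Omega_\ell$
but a set of arbitrarily small measure. Iterating, at $R=K^jR_\ell$ the
same part of $\Omega_\ell$ is covered by $O(R^{n+1/8})$ sets of diameter at
most $\delta$. Choose one pattern from each of these sets, add the zero
pattern, and let $\hat\W_\omega$ be the nearest of these to $\W_\omega$.
Since $\W\in L^4$, the uncovered part contributes at most $\delta^2$ to the
mean square error.
\end{proof}

\subsection{A lower bound for the number of patterns}

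\begin{proposition}\label{prop:lower}
If $\delta$ is small enough and $R$ is large, then every partition
$\mathcal P$ which $\delta$-describes the patterns at a scale $(r,R)$ has at
least $R^{n+1/2}$ cells.
\end{proposition}

We shall move $\omega$ by a random element of $V$, and read off that
element from the cell of $\mathcal P$, one digit at a time. The functions
in $V$ are merely measurable on $X$. The next lemma supplies norms adapted
to them.

\begin{lemma}\label{lem:core}
Let $\mathcal B$ be a $d$-dimensional space of functions on a probability
space $Y$, with every nonzero member nonzero almost everywhere. Let
$0<\epsilon<1$. There is a set $Y^\epsilon$ of measure at least
$1-\epsilon$ such that $\|b\|=\sup_{Y^\epsilon}|b|$ is a norm, and each
$b\in\mathcal B$ satisfies $|b|\ge\|b\|/2d$ on a set of measure at least
$\epsilon/6d$.
\end{lemma}

\begin{proof}
Let $l=\lceil2d/\epsilon\rceil$, and take independent points
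$x_0,\dots,x_l$. Select $d$ of them whose evaluation functionals have the
largest determinant in absolute value. By Cramer's rule, the other
functionals are combinations of these with coefficients in $[-1,1]$. By
symmetry, with probability at least $1-\epsilon/2$,
\[
|b(x_0)|\le d\max_{i\ge1}|b(x_i)|\quad\text{for all }b\in\mathcal B .
\]
Let $Y^\epsilon$ be the set of $x_0$ for which this event has conditional
probability at least $\frac12$. Its measure is at least $1-\epsilon$. For
$x_0\in Y^\epsilon$, the set where $|b|\ge|b(x_0)|/d$ has measure at least
$1/2l\ge\epsilon/6d$. In particular the supremum is finite.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:lower}]
Let $\nu(Y)=\|1_Y\W\|^2$ be the spectral measure of $\W$ on $X$. Write
$\nu_Y$ for its normalized restriction to $Y$. Fix a small $\epsilon>0$,
and then a large integer $K$. Implied constants may depend on $\epsilon$
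and on the system, but not on $K,\delta,r,R$ unless indicated. Put
\[
J=\lfloor(1-\epsilon)\log R/\log4K\rfloor .
\]

{\em Step 1: pieces of the spectrum.} Let $\mathcal B$ be the finite
dimensional space of functions on $X$ spanned by the coefficients of
$c(z)/(z-\theta)^{m-1}$, $c\in\D$, multiplied by $1,\theta,\dots,\theta^M$.
It contains the values of the polynomials in $\D$. Up to a null set,
$\{p\ne0\}$ is a countable union of sets $X_l$ of positive measure with
these properties.
\begin{enumerate}
\item[(a)] Each $b\in\mathcal B$ either vanishes on $X_l$ or is nonzero
almost everywhere on it.
\item[(b)] On $X_l$, $\theta$ is a Lipschitz function of $p$, and the
$\theta$-marginal of $\nu_{X_l}$ has bounded density.
\item[(c)] Uniformly for points of $X_l$, $\nu\{|p'-p|\le\tau\}\ll\tau$ for all $\tau>0$.
\end{enumerate}
For (a), take a subspace of $\mathcal B^*$ of least dimension which
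contains the evaluation functional with positive probability, remove its
preimage, and exhaust. For (b), use tame sets. For (c), Lebesgue's
differentiation theorem in $\theta$ gives the bound at almost every point
for the restriction of $\nu$ to a tame set. Besicovitch's differentiation
theorem in the variable $p$ transfers it to $\nu$ itself.

Let $\D_l$ consist of the $c\in\D$ whose values vanish on
$X_1,\dots,X_{l-1}$, and put $n_l=\dim\D_l/\D_{l+1}$. By proposition
\ref{prop:lie}(ii), $\sum n_l=n$. We keep only the finitely many $l$ with $n_l>0$.

For $z_0\in\R$ and $1\le i\le m-1$, let $F_i$ be the span of the
restrictions to $X_l$ of the functions $c^{(j)}(z_0)$, with $c\in\D_l$ and
$j\le m-1-i$. Then $F_1\supset F_2\supset\cdots$, and every element of $F_i$
has the form $(\theta-z_0)^ib$ with $b\in\mathcal B$.

Suppose that $c^{(j)}(z_0)$ vanishes on $X_l$ for all $j\le m-3$. Then at
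almost every point of $X_l$, the polynomial $c$ has $(m-2)+(m-1)>M$ roots,
so $c\in\D_{l+1}$. Thus $\D_l/\D_{l+1}$ embeds in
$F_2\oplus\dots\oplus F_{m-1}$. Since $F_1\supset F_2\ne0$,
\begin{equation}\label{eq:count}
\sum_{i\ge1}\dim F_i\ge n_l+1 .
\end{equation}

{\em Step 2: cells.} Divide $[-\beta,\beta]$ into $K^j$ equal intervals,
called the intervals of level $j$. Define partitions $\mathcal Y_j$ of
$X_l$ as follows. Put $\mathcal Y_0=\{X_l\}$. To get $\mathcal Y_{j+1}$,
split each $Y\in\mathcal Y_j$ into the set $Y^\epsilon$ of lemma
\ref{lem:core} and its complement, and then split by the intervals of
level $j+1$. At most $2^j$ cells of $\mathcal Y_j$ lie over any interval
of level $j$.

Let $\log K-\operatorname{def}(Y)$ be the entropy, under $\nu_Y$, of the
interval of level $j+1$. A $\nu_{X_l}$-random point determines a
{\em path} $Y_0\supset\dots\supset Y_J$. By (b), $\mathcal Y_J$ has entropy
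at least $J\log K-O(1)$. So
\[
\E\sum_{j<J}\operatorname{def}(Y_j)\le J\log2+O(1)\le J .
\]
Call $j<J$ {\em good} if $\operatorname{def}(Y_j)\le1/\epsilon$ and
$Y_{j+1}\subset Y_j^\epsilon$. The expected number of good $j$ is at least
$(1-2\epsilon)J$.

{\em Step 3: digits.} Fix a path, let $z_0$ be the midpoint of its last
interval, and let $j$ be good. Put $\epsilon'=\epsilon/(6\dim\mathcal B)$.
Let $\|\cdot\|$ and $\|\cdot\|'$ be the norms of lemma \ref{lem:core} for
$Y_j$, with parameters $\epsilon$ and $\epsilon'/4$.

A proportion $\tau$ of the $K$ subintervals has $\nu_{Y_j}$-measure at most
$(1/\epsilon+\log2)/\log(1/\tau)$. So $|\theta-z_0|\gg K^{-j}$ outside a set
of measure $\epsilon'/2$. Let $s=(\theta-z_0)^ib\in F_i$. Then
$|s|\gg K^{-ij}\|b\|$ on a set of measure at least $\epsilon'/2$. This set
meets $Y_j^{\epsilon'/4}$, so $\|s\|'\gg K^{-ij}\|b\|$. Consequently
\begin{equation}\label{eq:decay}
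|s|\ll K^{-i(j'-j)}\|s\|'\quad\text{on }Y_{j'},\qquad s\in F_i,\quad j<j'\le J .
\end{equation}
By John's theorem, $\|\cdot\|'$ is comparable to a Euclidean norm. Take an
orthonormal basis $s_h$ of $F_1$ adapted to the flag, and let $i_h$ be
maximal with $s_h\in F_{i_h}$. Represent $s_h$ by an element of $V$ in the
span of the values of $\D_l$. For a small constant $\gamma_1$ let
\[
S^0=\Big\{\sum_ht_hs_h:\ t_h\in\Z,\ 0\le t_h<\gamma_1K^{i_h}\Big\}.
\]
By \eqref{eq:count}, $K^{n_l+1}\ll_{\gamma_1}|S^0|\le K^{O(1)}$. Any two
elements of $S^0$ differ by at least a constant $\gamma_0$ on a subset of
$Y_j$ of relative measure $\gg1$.

We rescale $S^0$ so that these differences remain visible modulo $2\pi$.
Let $\varsigma$ be uniform in $[\varsigma_0,2\varsigma_0]$. If
$|y|\ge\gamma_0$, then $\dist(\varsigma y,2\pi\Z)<\gamma_0\varsigma_0/2$ has
probability $O(\varsigma_0)$. Choose $\varsigma_0$ small in terms of $K$
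alone. By Markov's inequality and a union bound over pairs, some
$S_{l,j}=\varsigma S^0$ satisfies
\begin{equation}\label{eq:sep}
\|e^{i(s-s')}-1\|_{L^2(\nu_{Y_j})}\ge\gamma_2\varsigma_0
\qquad(s\ne s'\in S_{l,j}),
\end{equation}
where $\gamma_2>0$ is independent of $K$ and $\gamma_1$. By
\eqref{eq:decay}, the elements of $S_{l,j}$ are
$O(\gamma_1\varsigma_0K^{-(j'-j-1)})$ on $Y_{j'}$. So we can fix $\gamma_1$,
independently of $K$, such that for any choice of $s_{l,j'}\in S_{l,j'}$,
\begin{equation}\label{eq:noise}
\sum_{j'<j,\ j'\text{ good}}|s_{l,j'}|\le\gamma_2\varsigma_0/4\quad\text{on }Y_j .
\end{equation}

{\em Step 4: a statistic for each cell.} Let
$\langle\cdot,\cdot\rangle_*$ be the inner product of patterns with respect
to a fixed smooth probability density supported in $\Pi_1$. For
$W,W'\in\HH^+$ with spectral measures $\nu_W,\nu_{W'}$, the variable
$\langle W_\omega,W'_\omega\rangle_*$ has mean $\langle W,W'\rangle$. By
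Wick's formula, for every $N$,
\begin{equation}\label{eq:var}
\operatorname{Var}\langle W_\omega,W'_\omega\rangle_*
\ll_N\iint(1+R|p-p'|)^{-N}d\nu_W\,d\nu_{W'} .
\end{equation}
For a cell $Y$ and $a\in V$ put
\[
\Psi_Y(\omega,a)=\frac{\langle\hat\W_\omega,(1_Y\W)_{\omega a}\rangle_*}{\nu(Y)},\qquad
\err(Y)=\sup_{a\in V}\E\Big|\Psi_Y(\omega,a)-\int e^{-ia}d\nu_Y\Big| .
\]
We claim that, uniformly in $j\le J$, as $R\to\infty$,
\begin{equation}\label{eq:err}
\sum_{Y\in\mathcal Y_j}\nu(Y)\err(Y)\ll\delta+o(1).
\end{equation}
Choose arbitrary $a_Y\in V$, and put $\W^Y=e^{ia_Y}1_Y\W$. By
\eqref{eq:var} and (c), $\langle\W_\omega,\W^Y_\omega\rangle_*$ has mean
$\int_Ye^{-ia_Y}d\nu$ and variance $O(\nu(Y)/R)$. The standard deviations
sum to $O(((2K)^J/R)^{1/2})=o(1)$. Next,
\[
\sum_Y|\langle\hat\W_\omega-\W_\omega,\W^Y_\omega\rangle_*|
\ll\|\hat\W_\omega-\W_\omega\|
\Big(\sum_{Y,Y'}|\langle\W^Y_\omega,\W^{Y'}_\omega\rangle_*|\Big)^{1/2}.
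\]
In the double sum, the terms $Y=Y'$ have total expectation $O(1)$. The
other inner products have mean zero, and their variances sum to $O(1/R)$.
At most $3(4K)^J$ pairs lie over equal or adjacent intervals. These
contribute $O(((4K)^J/R)^{1/2})=o(1)$ in expectation. The remaining pairs
have $|p-p'|\gg K^{-J}\ge R^{\epsilon-1}$ by (b), and are negligible by
\eqref{eq:var}. The Cauchy--Schwarz inequality now gives \eqref{eq:err}.

{\em Step 5: decoding.} Fix a path for each $l$. For all good pairs
$(l,j)$ choose $s_{l,j}\in S_{l,j}$ uniformly, independently of one another
and of $\omega$. Let $s$ be their sum, and put $\omega^*=\omega s$. Then
$\omega^*$ has law $\PP$ and is independent of the $s_{l,j}$. Order the
pairs by increasing $l$, and for equal $l$ by decreasing $j$.

Suppose that we know $\omega$, the digits preceding $s_{l,j}$, and the cell
of $\mathcal P$ containing $\omega^*$. Let $s^-$ be the sum of the known
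digits. For each candidate $s'\in S_{l,j}$ we know the point
$\omega(s^-+s')$, so we can compute $\Psi_{Y_j}(\omega^*,a)$ with
$a=s^-+s'-s$. The digits with larger $l$ vanish on $X_l$. So on $Y_j$,
\[
a=s'-s_{l,j}-\sum_{j'<j}s_{l,j'} .
\]
By \eqref{eq:sep} and \eqref{eq:noise}, the norm
$\|e^{ia}-1\|_{L^2(\nu_{Y_j})}$ is at most $\gamma_2\varsigma_0/4$ for the
true candidate, and at least $3\gamma_2\varsigma_0/4$ for all others. Hence
the candidate which maximizes $\Re\Psi_{Y_j}$ is wrong with probability
$O_K(\err(Y_j))$.

By Fano's inequality, the conditional mutual information between
$s_{l,j}$ and the cell of $\omega^*$ is at least
$\log|S_{l,j}|-\log2-O_K(\err(Y_j))$. By the chain rule, these informations
add up to at most $\log|\mathcal P|$. Average over the paths and use
\eqref{eq:err}:
\[
\log|\mathcal P|\ge J\Big((1-2\epsilon)\sum_l(n_l+1)\log K-O(1)-O_K(\delta)-o(1)\Big).
\]
Here $\sum_l(n_l+1)\ge n+1$. Take $\epsilon$ small, then $K$ large, then
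$\delta$ small. For large $R$ the right side exceeds $(n+\frac12)\log R$.
\end{proof}

Propositions \ref{prop:upper} and \ref{prop:lower} are incompatible. This
proves theorem \ref{thm:waves}, and with it theorem \ref{thm:smooth}.

\section{Unsmoothing}\label{sec:unsmooth}

We return to the random triple $(\Lambda,c,t)$ of section
\ref{sec:smooth}. Let $D$ be the closed unit disc and fix $b$ with
$|b|<1$. For integers $j\ge0$ the discs $D_j=j\rho b+(t+j\rho)D$ are
nested. Put
\[
X_j=\frac{\#\big(\Lambda\cap(c+D_{j+1}\setminus D_j)\big)-|D_{j+1}\setminus D_j|}{\sqrt{2\pi t\rho}} .
\]

\begin{proposition}\label{prop:sharp}
The variables $X_0,X_1,\dots$ converge jointly in law to independent
standard Gaussians.
\end{proposition}

\begin{proof}
Let $\phi(\eta)=|\eta|+\eta\cdot b$ and
\[
f_j(\eta)=\frac{e(j\phi(\eta)-3/8)\,\big(e(\phi(\eta))-1\big)}{(2\pi|\eta|)^{3/2}} .
\]
We first show that $X_j-2\Re W_T(f_j)\to0$ in $L^2$. Both variables are
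Fourier series in $c$ with no constant term. By Parseval's identity and
Siegel's formula, the mean square of their difference, for fixed $t$, is
the integral over $k\in\R^2$ of the squared difference of their coefficients.

For $|k|\ge1$, the asymptotics of the Bessel function $J_1$ give
\[
\int_{D_j}e(k\cdot y)\,dy=\frac{\sqrt t\,e(j\rho\,k\cdot b)}{\pi|k|^{3/2}}
\cos\Big(2\pi(t+j\rho)|k|-\frac{3\pi}4\Big)+O_j\big(T^{-1/2}|k|^{-3/2}\big).
\]
The main terms give exactly the coefficients of $2\Re W_T(f_j)$. The errors
contribute $O(1/(\rho T^2))$. For $|k|\le1$, differentiate the integral
with respect to $j$ and use $J_0(x),J_1(x)\ll x^{-1/2}$. This shows that
the coefficient of $X_j$ is $O(\rho^{1/2}|k|^{-1/2})$. The same bound holds
for $2\Re W_T(f_j)$, so this range contributes $O(\rho)$.

For $h>0$ and integral $j$, the integral
$\int_0^\infty\sin^2(\pi hr)\cos(2\pi jhr)\,r^{-2}dr$ equals $\pi^2h/2$ if
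$j=0$, and vanishes otherwise. In polar coordinates this gives
$2\Re\langle f_j,f_{j'}\rangle=\delta_{jj'}$. Apply theorem
\ref{thm:smooth} to real linear combinations of the $f_j$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By Fubini's theorem we may fix the area of $B$. Rescaling $T$, $\rho$ and
$H$, we may take it to be $\pi$. Then $B=g^{-1}(D+b)$ with $g\in SL_2(\R)$
and $|b|<1$, and
\[
N_B(t)=\#\big(\Lambda\cap t(D+b)\big),\qquad\Lambda=g\Z^2 .
\]
Convergence in measure passes to absolutely continuous measures. So we may
take $\Lambda$ Haar-random and $b$ uniform in $D$. Let $t$ have density
$w(t/T)/T$.

Let $y$ be uniform in the Voronoi cell of $\Lambda$. Replacing $b$ by
$b+y/t$ changes the law of $(\Lambda,b,t)$ by $o(1)$ in total variation. The
point $c=tb+y$ is uniform modulo $\Lambda$, conditionally on $b$ and $t$.
The disc $(t+j\rho)(D+b+y/t)$ is the translate of $c+D_j$ by $j\rho y/t$.
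The two discs therefore differ inside an annulus about $c+j\rho b$ of width
$O_{\Lambda,j}(\rho/T)$. On average over $c$, that annulus contains
$O_{\Lambda,j}(\rho)$ lattice points. By proposition \ref{prop:sharp}, the
variables $S_B(t+j\rho,\rho)/\sigma$, $j\ge0$, converge jointly in law to
independent standard Gaussians.

Let $\psi$ be bounded and continuous, with standard Gaussian mean zero. Put
\[
Y_l(t)=\frac1l\sum_{j<l}\psi\big(S_B(t+j\rho,\rho)/\sigma\big).
\]
Then $\limsup_T\E|Y_l|\ll l^{-1/2}$. Since $w$ is bounded below on $[1,3]$,
the same holds for $t$ uniform in $[T,3T]$. Over an interval of length $H$,
the means of $\psi(S_B(\cdot,\rho)/\sigma)$ and of $Y_l$ differ by
$O(l\rho/H)$. Let $T\to\infty$ and then $l\to\infty$. The mean of
$\psi(S_B(\cdot,\rho)/\sigma)$ over $[T,2T]$ tends to zero in probability.
So does its mean over $[t,t+H]$, for $t$ uniform in $[T,2T]$. As the
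Gaussian distribution function is continuous, finitely many test functions
$\psi$ control $\Delta_B$ to any given accuracy. Both assertions follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Austin, {\em Pleasant extensions retaining algebraic
structure, I}, J. Anal. Math. 125 (2015).

\bibitem{BT} M. V. Berry and M. Tabor, {\em Level clustering in the regular
spectrum}, Proc. Roy. Soc. London A 356 (1977).

\bibitem{Bl} P. Bleher, {\em On the distribution of the number of lattice
points inside a family of convex ovals}, Duke Math. J. 67 (1992).

\bibitem{BL1} P. Bleher and J. Lebowitz, {\em Energy-level statistics of
model quantum systems: universality and scaling in a lattice-point
problem}, J. Stat. Phys. 74 (1994).

\bibitem{BL2} P. Bleher and J. Lebowitz, {\em Variance of number of lattice
points in random narrow elliptic strip}, Ann. Inst. H. Poincar\'e Probab.
Statist. 31 (1995), 27--58.

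\bibitem{CLM} Z. Cheng, J. Lebowitz and P. Major, {\em On the number of
lattice points between two enlarged and randomly shifted copies of an
oval}, Probab. Theory Related Fields 100 (1994).

\bibitem{CGG} L. Colzani, B. Gariboldi and G. Gigante, {\em Variance of
lattice point counting in thin annuli}, arXiv:1807.06889.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, {\em Quadratic forms of
signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of
Math. 161 (2005).

\bibitem{FS} C. Foia\c s and \c S. Str\u atil\u a, {\em Ensembles de
Kronecker dans la th\'eorie ergodique}, C. R. Acad. Sci. Paris 267 (1968).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis,
{\em Regularity of the moments of the solution of a transport equation},
J. Funct. Anal. 76 (1988).

\bibitem{HB} D. R. Heath-Brown, {\em The distribution and moments of the
error term in the Dirichlet divisor problem}, Acta Arith. 60 (1992).

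\bibitem{HR} C. P. Hughes and Z. Rudnick, {\em On the distribution of
lattice points in thin annuli}, Int. Math. Res. Not. 2004, no. 13, 637--658.

\bibitem{KT} A. Katok and J.-P. Thouvenot, {\em Slow entropy type invariants
and smooth realization of commuting measure-preserving transformations},
Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{Maj} P. Major, {\em Poisson law for the number of lattice points in
a random strip with finite area}, Probab. Theory Related Fields 92 (1992).

\bibitem{Mar} J. Marklof, {\em Limit theorems for theta sums}, Duke Math. J.
97 (1999).

\bibitem{MZ} D. Montgomery and L. Zippin, {\em Topological transformation
groups}, Interscience, 1955.

\bibitem{R} M. Ratner, {\em Horocycle flows, joinings and rigidity of
products}, Ann. of Math. 118 (1983).

\bibitem{Sch} S. Schlie, {\em On the randomized lattice-point count
problem}, arXiv:2611.16769.

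\bibitem{Sie} C. L. Siegel, {\em A mean value theorem in geometry of
numbers}, Ann. of Math. 46 (1945).

\bibitem{Si} Ya. G. Sinai, {\em Poisson distribution in a geometric
problem}, Adv. Soviet Math. 3 (1991).

\bibitem{W1} I. Wigman, {\em The distribution of lattice points in elliptic
annuli}, Q. J. Math. 57 (2006); arXiv:math/0407049.

\bibitem{W2} I. Wigman, {\em Statistics of lattice points in thin annuli for
generic lattices}, Doc. Math. 11 (2006); arXiv:math/0506322.

\end{thebibliography}

\end{document}
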